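\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\bG}{\overline{\Gamma}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\title{On the Abel--Jacobi Maps of Fano Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14C25, 14C30, 14J45}

\begin{abstract}
We determine when a very general Fano threefold $X$ carries a family of
$1$-cycles whose Abel--Jacobi map is surjective with rationally connected
general fiber. This happens exactly when $X$ is rational or birational to a
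cubic. In the remaining thirteen deformation families, quartics among them,
$X$ has no universal codimension two cycle, and the integral Hodge conjecture
fails on the product of $X$ with a suitable curve. The corresponding failures
also occur for the very general cubic fivefold. The main tool is a
specialization theorem for families of cycles parameterized by curves.
\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$. Homology and cohomology have integer
coefficients, and Fano varieties are smooth. A statement holds for the very
general member of a family if it holds outside a countable union of proper
closed subsets of the base. A node is an ordinary double point.

Let $X$ be a rationally connected threefold and $J(X)$ its intermediate
Jacobian. A family of $1$-cycles on $X$ with smooth projective base $B$ has an
Abel--Jacobi map $B\to J(X)$. For divisors on a curve, the symmetric powers of
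large degree are projective bundles over the Jacobian, and the Jacobian itself
carries a Poincar\'e divisor. Voisin \cite{Voi13} asked whether the analogous
statements hold for $X$:
\begin{enumerate}
\item[(R)] some family of cycles has a surjective Abel--Jacobi map with
rationally connected general fiber;
\item[(U)] some family of cycles with base $J(X)$ has the identity as its
Abel--Jacobi map.
\end{enumerate}
A family as in (U) is called a universal cycle, and clearly (U) implies (R).
Property (R) is a weak form of a question of de Jong and Starr, discussed in
\cite{Voi13}, in which $B$ is required to be a space of rational curves.

In this article we decide (R) for the very general member of each of the $105$
families of Fano threefolds. It holds if $X$ is rational or birational to a
smooth cubic, and it fails otherwise (Theorem \ref{T:main}). The failure
occurs in thirteen families, and it can be detected on a curve: there is a
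morphism $C\to J(X)$ from a smooth projective curve which is not the
Abel--Jacobi map of any family of cycles over $C$. We prove the same for
$2$-cycles on the very general cubic fivefold (Theorem \ref{T:fivefold}).

The positive cases are known. For cubic threefolds (R) comes from elliptic
quintics, see \cite{MT01}, \cite{IM00} and \cite{Dru00}. For rational curves
on cubics and on intersections of two quadrics see \cite{HRS02} and
\cite{Cas04}. The closest negative result is due to Voisin \cite{Voi15}, who
showed that (U) fails for the desingularization of a very general quartic
double solid with seven nodes. She proves that the diagonal has no integral
cohomological decomposition. When $H^3$ is torsion free, this means that
either (U) fails or the minimal curve class of $J(X)$ is not algebraic. The
second alternative is excluded in her example because $\dim J(X)=3$. That
argument does not reach our thirteen families, where $\dim J(X)\ge 8$, and we
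know of no earlier example of a Fano threefold without (R). Hassett and
Tschinkel \cite{HT19} proved stable irrationality for the same thirteen
families. Stable irrationality does not by itself contradict (R), since the
very general cubic is stably irrational \cite{EGS25}.

Our method is a form of the degeneration method of \cite{Voi15} and
\cite{CTP16} in which the diagonal plays no role. Suppose that $X$ degenerates
to a nodal threefold $X_0$. Then $J(X)$ degenerates to a semiabelian variety,
as in Clemens' study of double solids \cite{Cle83}. We let a curve in $J(X)$
degenerate with it, so that the limit contains a one-parameter subgroup of the
torus. The loop of this subgroup bounds a disc in the total space of the
curves. Any family of cycles must therefore send it to a class that dies in
$H_3(X_0)$. On the other hand, the loops of the torus account for the torsion
in $H_3$ of a resolution of $X_0$. So the torsion class of Artin and Mumford
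\cite{AM72} obstructs the existence of cycles on the nearby smooth fibers.
Degenerating the curve factor of a product was used by Benoist and Ottem
\cite{BO20} to obtain nonalgebraic classes when the other factor is a fixed
Enriques surface. Here both factors degenerate together.

In \S 2 we introduce a lifting property (L) which follows from (R). In \S 3 we
show that (L) is preserved by specialization. In \S 4 we connect each of the
thirteen families to the Artin--Mumford threefold by explicit degenerations.
The conclusions are drawn in \S 5.

\section{Families of Cycles over Curves}

Fix $n\ge 1$ and put $m=2n+1$. Let $M$ be a complex manifold of dimension $b$
and $N$ a possibly singular complex space. Let $Z$ be a cycle of dimension
$b+n$ on $M\times N$ whose support is proper over $M$, and let $p$ and $q$ be
the projections of the support to $M$ and $N$. Using $H_1(M)=H^{2b-1}_c(M)$
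and the Borel--Moore class of $Z$, define
\[
Z_*:H_1(M)\to H_m(N),\qquad a\mapsto q_*(p^*a\cap[Z]).
\]
Let $i:D\hookrightarrow M$ be a smooth divisor such that $D\times N$ contains
no component of $Z$, and let $Z_D$ be the intersection cycle on $D\times N$.
The cycle class map is compatible with intersection by a Cartier divisor
\cite[Chapter 19]{Ful98}, so the projection formula gives
\begin{equation}
\label{E:restrict}
Z_*\circ i_*=(Z_D)_* .
\end{equation}
No smoothness of $N$ is needed here.

A smooth connected projective variety $X$ of dimension $m$ has \emph{level
one} if $H^{p,q}(X)=0$ for $p+q=m$ and $|p-q|>1$. Uniruled threefolds and
cubic fivefolds have level one. We always twist $H_m$ so that it has weight
$-1$ for smooth projective varieties. If $X$ has level one, then $J(X)$ is the
abelian variety whose first homology is $H_m(X)$ modulo torsion.

A \emph{family of cycles} over a smooth connected projective variety $B$ is a
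cycle $Z$ of dimension $\dim B+n$ on $B\times X$. Its Abel--Jacobi map
$\phi_Z:B\to J(X)$ is defined up to translation and induces $Z_*$ on $H_1$,
modulo torsion. So (R) and (U) make sense for $X$. We add a third property.
\begin{enumerate}
\item[(L)] The group $H_m(X)$ is torsion free, and for every smooth projective
curve $C$ and every morphism $f:C\to J(X)$ there is a cycle $Z$ of dimension
$n+1$ on $C\times X$ with $Z_*=f_*$.
\end{enumerate}

The first lemma is an argument from \cite{Voi13}.

\begin{lemma}
\label{L:RL}
If $H_m(X)$ is torsion free, then {\rm (R)} implies {\rm (L)}.
\end{lemma}

\begin{proof}
Let $\phi_Z:B\to J(X)$ be as in (R). Translating $f$ does not change $f_*$, so
we may assume that $f(C)$ meets the open set over which $\phi_Z$ is smooth
with rationally connected fibers. By \cite{GHS03} there is a morphism
$s:C\to B$ with $\phi_Z\circ s=f$. The pullback of $Z$ along $s$ induces
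$f_*$.
\end{proof}

\begin{lemma}
\label{L:hodge}
Suppose that $X$ has level one and that $H_m(X)$ is torsion free.

\noindent
(i) If {\rm (L)} fails, then for some smooth projective curve $C$ there is a
nonalgebraic integral Hodge class in $H^{m+1}(C\times X)$.

\noindent
(ii) If $X$ is a Fano threefold satisfying {\rm (L)}, then for every such $C$
all integral Hodge classes in $H^4(C\times X)$ are algebraic.
\end{lemma}

\begin{proof}
The integral Hodge classes in $H^1(C)\otimes H^m(X)$ are the morphisms of
Hodge structures $H_1(C)\to H_m(X)$, and these are exactly the maps $f_*$. The
component of the class of a cycle $Z$ in this K\"unneth summand is $Z_*$. This
gives (i). For (ii) it remains to treat the summands $H^2(C)\otimes H^2(X)$
and $H^0(C)\otimes H^4(X)$. The first is algebraic by the Lefschetz $(1,1)$
theorem. The second is algebraic by the integral Hodge conjecture for uniruled
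threefolds \cite{Voi06}.
\end{proof}

\begin{lemma}
\label{L:birational}
For threefolds of level one, {\rm (L)} and {\rm (R)} are birational
invariants.
\end{lemma}

\begin{proof}
By weak factorization \cite{AKMW02} it is enough to compare $X$ with a blow-up
$X'$ along a smooth center. A point changes nothing, so let the center be a
curve $D$. Then
\[
H_3(X')=H_3(X)\oplus H_1(D),\qquad J(X')=J(X)\times J(D),
\]
and the inclusions and projections are induced by correspondences. Every
morphism of Hodge structures $H_1(C)\to H_1(D)$ is induced by a divisor on
$C\times D$. This settles (L).

If a family over $B$ gives (R) for $X$, then adding a Poincar\'e divisor
produces a family over $B\times J(D)$ that gives (R) for $X'$. Conversely, let
$\phi:B'\to J(X')$ give (R) for $X'$. For general $d\in J(D)$ the preimage of
$J(X)\times\{d\}$ is smooth, and its general fiber over $J(X)$ is rationally
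connected. Restrict the family to the component that dominates $J(X)$ and push
it forward to $X$.
\end{proof}

\section{The Specialization of Families of Cycles}

Throughout this section $\cX\to P$ is a flat projective morphism to a smooth
connected variety, with general fiber smooth of dimension $m$ and level one.
Over the open set where the fibers $X_t$ are smooth, their intermediate
Jacobians form an abelian scheme $\cJ$. Until Theorem \ref{T:special} we also
assume that $H_m(X_t)$ is torsion free for the smooth fibers. We fix a point
$0\in P$ and a smooth morphism $G\to P$ that extends $\cJ$.

\begin{lemma}
\label{L:thicken}
Let $\Gamma$ be a smooth connected curve and $g:\Gamma\to G_0$ a morphism.
After removing finitely many points from $\Gamma$, there are an affine variety
$\cC^\circ$, a smooth morphism $\cC^\circ\to P$ with fiber $\Gamma$ over $0$,
and a $P$-morphism $\cC^\circ\to G$ that extends $g$.
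\end{lemma}

\begin{proof}
Consider the henselization of the local ring of $\Gamma\times P$ at the
generic point of $\Gamma\times\{0\}$. As $G\to P$ is smooth, $g$ lifts from
the residue field to this ring. The lift is defined on an \'etale neighborhood
of that generic point. Shrink the neighborhood until it is affine and its
fiber over $0$ is an open subset of $\Gamma$.
\end{proof}

We call such an extension a \emph{thickening} of $g$. Let $C_t$ be the smooth
compactification of the fiber of $\cC^\circ$ over $t$. It may be disconnected.
When $X_t$ is smooth we obtain a morphism $g_t:C_t\to J(X_t)$. We say that $t$
is \emph{algebraic} for the thickening if $g_{t*}$ is induced by a cycle on
$C_t\times X_t$. This is the case whenever $X_t$ satisfies (L).

\begin{lemma}
\label{L:spread}
Suppose that the algebraic points of a thickening do not lie in a countable
union of proper closed subsets of $P$. Then there are a dominant generically
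finite morphism $P'\to P$ and a flat family of cycles $Z_t$ on
$C_t\times X_t$, parameterized by $P'$, with $Z_{t*}=g_{t*}$. In particular,
the algebraic points contain a dense open subset of $P$.
\end{lemma}

\begin{proof}
Restrict to a dense open subset of $P$ over which the $X_t$ and the $C_t$ form
smooth projective families and the $g_{t*}$ form a morphism of local systems.
The pairs $(t,Z)$, with $Z$ a cycle on $C_t\times X_t$, are parameterized by
countably many irreducible varieties $\cH$, namely components of fiber
products of relative Hilbert schemes. On each $\cH$ the difference
$Z_*-g_{t*}$ is a section of a local system, so it vanishes everywhere or
nowhere. By hypothesis, one of the $\cH$ on which it vanishes dominates $P$.
Take for $P'$ a multisection.
\end{proof}

Suppose now that $P=T$ is a curve and that $X_t$ is smooth for $t\ne 0$.
Choose a small disc $\Delta$ about $0$, so that $X_0\subset\cX_\Delta$ is a
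homotopy equivalence. For $t\in\Delta\setminus\{0\}$ we get a map
\[
c:H_m(X_t)\to H_m(\cX_\Delta)=H_m(X_0).
\]
Since $G\to T$ is smooth, a compact cycle in $G_0$ can be moved into the
nearby fibers. This defines
\[
e:H_1(G_0)\to H_1(G_t)=H_m(X_t).
\]
The composite $c\circ e$ does not depend on $t$ and is not changed by a finite
base change of $T$. The following proposition is the geometric heart of the
paper.

\begin{proposition}
\label{P:limit}
Let $g:\Gamma\to G_0$ have a thickening over $T$ with uncountably many
algebraic points, and let $j:\Gamma\hookrightarrow\bG$ be the smooth
compactification. Then there is a cycle $Z_0$ of dimension $n+1$ on
$\bG\times X_0$ such that
\[
Z_{0*}\circ j_*=c\circ e\circ g_*:H_1(\Gamma)\to H_m(X_0).
\]
\end{proposition}

\begin{proof}
Removing points from $\Gamma$ is harmless, because $H_1$ of the smaller curve
surjects onto $H_1(\Gamma)$. Apply Lemma \ref{L:spread}, replace $T$ by its
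normalization in the function field of $P'$, and replace $0$ by a point above
it. After this base change $\cC^\circ\to T$ is still smooth with special fiber
$\Gamma$.

Embed $\cC^\circ$ as a dense open subset of a smooth surface $\cC$, projective
over $T$. After some blow-ups outside $\cC^\circ$, the closure of $\Gamma$ in
$\cC$ is $\bG$. Over a dense open subset of $T$ the fibers of $\cC$ are the
$C_t$, and we have the cycles $Z_t$. Let $\cZ$ be the closure of this family
in $\cC\times_T\cX$. It has dimension $n+2$, it is proper over $\cC$, and each
of its components dominates $T$. As $\cC$ is smooth, we obtain
\[
\cZ_*:H_1(\cC_\Delta)\to H_m(\cX_\Delta)=H_m(X_0).
\]
Let $Z_0$ be the intersection of $\cZ$ with the divisor $\bG\times\cX$. It is
supported on $\bG\times X_0$.

Let $\gamma$ be a loop in $\Gamma$. Move it inside $\cC^\circ$ to a loop
$\gamma_t$ in a nearby fiber. Then $\gamma$ and $\gamma_t$ are homologous in
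$\cC_\Delta$, and $g_{t*}\gamma_t=e(g_*\gamma)$. Applying (\ref{E:restrict})
to the divisors $\bG$ and $C_t$ of $\cC_\Delta$, we find
\[
Z_{0*}(j_*\gamma)=\cZ_*\gamma=\cZ_*\gamma_t=c(Z_{t*}\gamma_t)
=c(g_{t*}\gamma_t)=c(e(g_*\gamma)).\qedhere
\]
\end{proof}

\begin{corollary}
\label{C:smooth}
Let $\cX\to P$ be smooth, with $P$ of any dimension. If one fiber fails
{\rm (L)}, then the very general fiber fails {\rm (L)}.
\end{corollary}

\begin{proof}
Let $f:C\to J(X_0)$ be a morphism such that $f_*$ is not induced by a cycle.
Take $G=\cJ$ and thicken $f$. If the conclusion is false, then by Lemma
\ref{L:spread} the algebraic points contain a dense open subset of $P$.
Restrict to a smooth curve through $0$ that meets this subset. Here
$c\circ e$ is the identity, so Proposition \ref{P:limit} shows that $f_*$ is
induced by a cycle. This is a contradiction.
\end{proof}

To treat singular fibers we recall three standard facts. In the first two the
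base is a curve $T$.

\noindent
(a) Let $\mathcal V\to T$ be flat and projective, and smooth away from $0$.
Let $U\subset V_0$ be an open set along which it is smooth. Moving cycles into
a nearby fiber gives a map $H_k(U)\to H_k(V_t)$ whose image is invariant under
monodromy. This map is a morphism of mixed Hodge structures when the target
has the limit structure. Indeed, it is Poincar\'e dual to the map on
cohomology induced by the natural morphism from the extension by zero of
$\Q_U$ to the complex of nearby cycles, and this morphism comes from mixed
Hodge modules \cite{Sai90}.

\noindent
(b) Suppose that the monodromy of $\cJ$ about $0$ is unipotent, and let $G$ be
the identity component of its N\'eron model. Then $G_0$ is semiabelian, and
$e$ identifies $H_1(G_0)$ with the monodromy invariants in $H_1(G_t)$, see
\cite[\S\S 2--3]{Gro72}. By (a), applied to a projective closure of $G$, this
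is an isomorphism of mixed Hodge structures.

\noindent
(c) The functor $H_1$ is an equivalence from semiabelian varieties to torsion
free, graded polarizable mixed Hodge structures with types among $(-1,0)$,
$(0,-1)$, $(-1,-1)$, see \cite[10.1.3]{Del74}. A smooth curve $\Gamma$ has the
same $H_1$ as its semiabelian Albanese variety. Hence, for $A$ semiabelian,
every morphism of mixed Hodge structures $H_1(\Gamma)\to H_1(A)$ is induced by
a morphism $\Gamma\to A$.

Let $X_0$ be an integral projective variety of dimension $m$. A projective
resolution $\rho:Y\to X_0$ is \emph{admissible} if $Y$ has level one and
$\rho$ is an isomorphism over a dense open set $U$ whose complement
$E=Y\setminus U$ has the following properties: it is a disjoint union of
smooth varieties, its cohomology vanishes in odd degrees, and $H^{2n}(E)$ has
type $(n,n)$. If $X_0$ has only nodes and their blow-up has level one, then
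this blow-up is admissible, since $E$ is a union of smooth quadrics.

\begin{proposition}
\label{P:singular}
Suppose that $P=T$ is a curve and that $X_0$ has an admissible resolution $Y$.
If uncountably many smooth fibers satisfy {\rm (L)}, then so does $Y$.
\end{proposition}

\begin{proof}
Shrinking $T$ and making a finite base change, we may assume that $X_t$ is
smooth for $t\ne0$ and that the monodromy is unipotent. Take $G$ as in (b).
The exact sequence
\[
H^{2n}(E)\to H^m_c(U)\to H^m(Y)\to H^m(E)=0
\]
and Poincar\'e duality give an exact sequence
\begin{equation}
\label{E:extension}
0\to K\to H_m(U)\stackrel{\iota}{\to}H_m(Y)\to 0
\end{equation}
in which $K_\Q$ has type $(-1,-1)$. Since $H_m(E)=0$, the restriction to
Borel--Moore homology
\[
r_Y:H_m(Y)\to H_m^{\rm BM}(U)
\]
is injective. It factors as $r\circ\rho_*$, where $r$ is the restriction from
$X_0$ to $U$. Let $u:H_m(U)\to H_m(X_t)$ be the map of (a). By construction
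$c\circ u=\rho_*\circ\iota$.

We claim the following. Let $\Gamma$ be a smooth connected curve and let
$a:H_1(\Gamma)\to H_m(U)$ be a homomorphism that respects the mixed Hodge
structures. Then there is a cycle $Z$ on $\bG\times Y$ with
\begin{equation}
\label{E:claim}
\iota\circ a=Z_*\circ j_* .
\end{equation}
By (a), (b) and (c) there is a morphism $g:\Gamma\to G_0$ with
$e\circ g_*=u\circ a$. Any thickening of $g$ has uncountably many algebraic
points, so Proposition \ref{P:limit} gives a cycle $Z_0$ on $\bG\times X_0$
with
\[
Z_{0*}\circ j_*=c\circ u\circ a=\rho_*\circ\iota\circ a.
\]
Let $Z$ be the closure in $\bG\times Y$ of the restriction of $Z_0$ to
$\bG\times U$. The cycles $\rho_*Z$ and $Z_0$ differ by a cycle on
$\bG\times(X_0\setminus U)$, whose action is killed by $r$. Hence
\[
r_Y\circ Z_*\circ j_*=r\circ Z_{0*}\circ j_*=r_Y\circ\iota\circ a.
\]
As $r_Y$ is injective, the claim follows.

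Now let $\tau\in H_m(Y)$ be a torsion class and lift it to $w\in H_m(U)$. A
multiple of $w$ lies in $K$, so $w$ has type $(-1,-1)$. Apply the claim to
$\Gamma=\gm$, with $a$ sending a generator of $H_1(\gm)$ to $w$. Since
$H_1(\PP^1)=0$, equation (\ref{E:claim}) gives $\tau=0$. So $H_m(Y)$ is
torsion free.

It now follows from (\ref{E:extension}) and (c) that $H_m(U)$ modulo torsion
is the first homology of an extension $A$ of $J(Y)$ by a torus. Let
$f:C\to J(Y)$ be a morphism from a smooth connected projective curve. A torsor
under a split torus is Zariski locally trivial, so $f$ lifts to $A$ over a
dense open subset $\Gamma\subset C$. As $H_1(\Gamma)$ is free, the induced map
on homology lifts to a homomorphism $a:H_1(\Gamma)\to H_m(U)$ with
$\iota\circ a=f_*\circ j_*$. Since $j_*$ is surjective, (\ref{E:claim}) gives
$f_*=Z_*$.
\end{proof}

\begin{theorem}
\label{T:special}
Let $\cX\to P$ be a flat projective morphism to a smooth connected variety,
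with general fiber smooth of dimension $m$ and level one. Suppose that some
fiber has an admissible resolution that fails {\rm (L)}. Then the very general
fiber fails {\rm (L)}.
\end{theorem}

\begin{proof}
If $H_m$ of the smooth fibers has torsion there is nothing to prove. Otherwise
restrict to a smooth curve that passes through the given point and meets the
locus of smooth fibers. By Proposition \ref{P:singular} some smooth fiber
fails (L). Now apply Corollary \ref{C:smooth} to the family of all smooth
fibers.
\end{proof}

\section{The Degenerations of Fano Threefolds}

We use the classification of Iskovskikh and Mori--Mukai, with its usual
numbering, see \cite{IP99}. There are $105$ deformation families, each with a
smooth connected parameter space. In $88$ of them the general member is
rational. In the four families 1-7, 1-13, 2-5 and 2-11 it is birational to a
smooth cubic. The other thirteen are listed below, see also \cite{HT19}.

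\begin{center}
\begin{tabular}{ll}
1-1 & double cover of $\PP^3$ branched in a sextic\\
1-2 & quartic in $\PP^4$\\
1-3 & intersection of a quadric and a cubic in $\PP^5$\\
1-4 & intersection of three quadrics in $\PP^6$\\
1-5 & Gushel--Mukai threefold\\
1-11 & sextic in $\PP(1,1,1,2,3)$\\
1-12 & double cover of $\PP^3$ branched in a quartic\\
2-1 & blow-up of 1-11 along an elliptic curve\\
2-2 & double cover of $\PP^1\times\PP^2$ branched in degree $(2,4)$\\
2-3 & blow-up of 1-12 along an elliptic curve\\
2-6 & divisor of degree $(2,2)$ in $\PP^2\times\PP^2$\\
2-8 & double cover of ${\rm Bl}_p\PP^3$ branched in an anticanonical surface\\
3-1 & double cover of $(\PP^1)^3$ branched in degree $(2,2,2)$
\end{tabular}
\end{center}

Families 1-5 and 2-6 also contain double covers branched in an anticanonical
surface. The base of the cover is a smooth section of ${\rm Gr}(2,5)$ by a
$\PP^6$ for 1-5, and a smooth hyperplane section of $\PP^2\times\PP^2$ for
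2-6.

\begin{theorem}
\label{T:thirteen}
The very general member of each of these thirteen families fails {\rm (L)}.
\end{theorem}

By Theorem \ref{T:special} and Lemma \ref{L:birational}, it is enough to
degenerate some members of the family to a nodal threefold that is birational
to a smooth threefold failing (L). This gives one smooth member that fails
(L), and a second application of Theorem \ref{T:special} gives the very
general one. All threefolds below are uniruled, so their resolutions have
level one.

The starting point is the example of Artin and Mumford, see \cite{AM72} and
\cite{Bea16}. Take a general $\PP^3$ in the $\PP^9$ of quadric surfaces, and
let $S_0\subset\PP^3$ be the quartic of singular quadrics. It has ten nodes,
at the quadrics of rank two, and no other singularities. A resolution of the
double cover branched in $S_0$ has a class of order two in $H^3\cong H_3$, so
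it fails (L). The ten nodes are a general linear section of an irreducible
nondegenerate variety, so they are in linear general position.

For $0\le k\le 5$ let $M_k$ be the blow-up of $\PP^3$ at $k$ of these nodes.
Let $|A|$ be the linear system on $M_k$ of quadrics through the $k$ points. It
has no base points, and $2A=-K_{M_k}$. Let $Y_k$ be the double cover of $M_k$
branched in a very general member of $|2A|$.

\begin{lemma}
\label{L:Yk}
The smooth threefold $Y_k$ fails {\rm (L)}.
\end{lemma}

\begin{proof}
The strict transform of $S_0$ is a member of $|2A|$ with $10-k$ nodes and no
other singularities. The double cover branched in it is nodal and birational
to the Artin--Mumford threefold. Apply Theorem \ref{T:special} to the family
of double covers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:thirteen}]
\emph{Families 1-12 and 2-8.} These contain $Y_0$ and $Y_1$.

\emph{Families 2-6, 1-5, 1-4 and 1-3.} Let $2\le k\le 5$. The system $|A|$
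maps $M_k$ birationally onto a del Pezzo threefold $N_k\subset\PP^{9-k}$ of
degree $8-k$. It contracts the lines joining pairs of the $k$ points to nodes,
and it is an isomorphism elsewhere. These threefolds are classical, see for
example \cite{Pro13}:
\begin{itemize}
\item $N_2$ is a hyperplane section of $\PP^2\times\PP^2$;
\item $N_3$ is a section of ${\rm Gr}(2,5)$ by a $\PP^6$;
\item $N_4$ is the intersection of two quadrics
$x_{01}x_{23}=x_{02}x_{13}=x_{03}x_{12}$;
\item $N_5$ is the Segre cubic.
\end{itemize}
They are projectively normal, so the branch surface of $Y_k$ is cut out by a
quadric $q$, which misses the nodes of $N_k$. The double cover $t^2=q$ of
$N_k$ is therefore a nodal threefold $X_k$, birational to $Y_k$. Deform $N_k$
to a smooth threefold of the same description and keep the equation $t^2=q$.
For $k=2,3,4,5$ this deforms $X_k$ to smooth members of 2-6, 1-5, 1-4 and 1-3
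respectively.

\emph{Family 1-2.} Consider the complete intersections
\begin{equation}
\label{E:23}
x_0x_1+q=0,\qquad x_0q'+h=0
\end{equation}
in $\PP^5$, where $q$, $q'$ and $h$ are forms of degrees $2$, $2$ and $3$ in
$x_1,\ldots,x_5$. They are singular at $p=(1:0:\cdots:0)$, and we keep only
those with a node there. The general one is smooth away from $p$. At a node of
$X_5$ the quadric is smooth and the cubic is singular, so $X_5$ has the form
(\ref{E:23}). Blow up $p$ in every member and apply Theorem \ref{T:special}.
This shows that the resolution of the very general threefold (\ref{E:23})
fails (L). Eliminating $x_0$ maps it birationally onto the quartic
\[
x_1h=qq'
\]
in $\PP^4$. By Bertini's theorem this quartic is smooth where $x_1\ne0$. On
$x_1=0$ its singularities are the twelve nodes $x_1=q=q'=h=0$.

\emph{Family 1-1.} Consider the quartics
\[
x_0^2f_2+2x_0f_3+f_4=0
\]
with a node at $p=(1:0:0:0:0)$, where $f_i$ has degree $i$ in
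$x_1,\ldots,x_4$. The nodal quartic just constructed has this form. As before,
the blow-up at $p$ of the very general one fails (L). Projection from $p$
makes it birational to the double solid
\[
t^2=f_3^2-f_2f_4,
\]
whose singularities are the twenty-four nodes $t=f_2=f_3=f_4=0$.

\emph{Family 3-1.} Take $k=3$ and place the three points at infinity on the
coordinate axes of $\mathbb A^3\subset\PP^3$. The quartics singular at these
points are the polynomials in $x_1,x_2,x_3$ of degree at most two in each
variable and of total degree at most four. Viewed on $(\PP^1)^3$, they are
exactly the forms of degree $(2,2,2)$ that are singular at
$(\infty,\infty,\infty)$. This point is their only base point, and the general
form has a node there. The corresponding double cover of $(\PP^1)^3$ has one
node, and for a very general form it is birational to $Y_3$.

\emph{Family 2-2.} Let $f(x_1,x_2,x_3)$ be a very general polynomial of degree
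at most two in each variable. View it as a form of degree $(2,4)$ on
$\PP^1\times\PP^2$, with $x_2$ and $x_3$ as affine coordinates on $\PP^2$. Let
$X_0$ be the double cover $t^2=f$. This threefold is not nodal, so we exhibit
an admissible resolution.

Let $\Sigma$ be the blow-up of $\PP^2$ at the points at infinity of the two
axes, with exceptional curves $e_1$ and $e_2$. It maps to $\PP^1\times\PP^1$.
On $\PP^1\times\Sigma$ the pullback of the branch divisor is
\[
D+2(\PP^1\times e_1)+2(\PP^1\times e_2),
\]
where $D$ is the pullback of the divisor of $f$ on $(\PP^1)^3$. By Bertini's
theorem $D$ is smooth and meets each $\PP^1\times e_i$ in a smooth curve of
degree $(2,2)$. The double cover $Y$ of $\PP^1\times\Sigma$ branched in $D$ is
thus a resolution of $X_0$. Its exceptional locus consists of two disjoint
smooth quartic del Pezzo surfaces, so it is admissible. It fails (L) because
it is birational to a very general member of 3-1.

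\emph{Family 1-11.} Let $a_i$ be very general forms of degree $i$ in three
variables, and consider the sextic
\[
y^2+a_3y=z^3+a_2z^2+a_4z
\]
in $\PP(1,1,1,2,3)$, where $z$ has weight two and $y$ has weight three. It
misses the singular points of the ambient space. It is smooth at the point
where the first three coordinates vanish, and by Bertini's theorem its
singularities lie on the plane $y=z=0$. They are the twelve nodes
$y=z=a_3=a_4=0$. Substituting $y=wz$ and dividing by $z$ gives a quadratic
equation for $z$, so the sextic is birational to
\[
t^2=(w^2-a_2)^2+4a_3w-4a_4 .
\]
Every quartic surface has an equation $w^4+b_2w^2+b_3w+b_4$ in suitable
coordinates. So this is a very general member of 1-12, and it fails (L).

\emph{Families 2-1 and 2-3.} These follow from 1-11 and 1-12 by Lemma
\ref{L:birational}.
\end{proof}

\section{The Abel--Jacobi Map of a Very General Fano Variety}

\begin{theorem}
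\label{T:main}
Let $X$ be a very general member of a deformation family of Fano threefolds.
The following are equivalent.

\noindent
(i) There is a family of $1$-cycles on $X$ whose Abel--Jacobi map is
surjective with rationally connected general fiber.

\noindent
(ii) For every smooth projective curve $C$, all integral Hodge classes in
$H^4(C\times X)$ are algebraic.

\noindent
(iii) The threefold $X$ is rational or birational to a smooth cubic threefold.
\end{theorem}

\begin{proof}
The group $H_3(X)$ is torsion free for every Fano threefold, by the
classification \cite{IP99}. So (i) implies (ii) by Lemmas \ref{L:RL} and
\ref{L:hodge}(ii).

If (iii) is false, then $X$ belongs to one of the thirteen families of \S 4.
It fails (L) by Theorem \ref{T:thirteen}, and (ii) is false by Lemma
\ref{L:hodge}(i).

Finally, (R) is trivial for $\PP^3$. For a smooth cubic threefold, the
Abel--Jacobi map of the family of elliptic normal quintics is dominant, with
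general fiber birational to $\PP^5$, see \cite{MT01}, \cite{IM00} and
\cite{Dru00}. So (iii) implies (i) by Lemma \ref{L:birational}.
\end{proof}

\begin{corollary}
Let $X$ be a very general member of one of the thirteen families of \S 4, for
example a very general quartic threefold.

\noindent
(i) There is no universal codimension two cycle on $J(X)\times X$.

\noindent
(ii) No irreducible family of curves on $X$, of any genus and degree, has a
dominant Abel--Jacobi map with rationally connected general fiber. In
particular, the Abel--Jacobi map never identifies $J(X)$ with the maximal
rationally connected quotient of a space of rational curves on $X$.
\end{corollary}

\begin{proof}
A universal cycle would give (R). So would a family as in (ii), after passing
to a smooth projective model of its base and taking the closure of the family.
\end{proof}

The method is not confined to threefolds. The smooth hypersurfaces of level
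one, of degree and odd dimension at least three, are the cubic and quartic
threefolds and the cubic fivefolds \cite{Rap72}. The next theorem therefore
decides (R) for the one remaining family of hypersurfaces.

\begin{theorem}
\label{T:fivefold}
Let $X\subset\PP^6$ be a very general cubic. Then {\rm (R)} and {\rm (U)} fail
for $2$-cycles on $X$, and for some smooth projective curve $C$ there is a
nonalgebraic integral Hodge class in $H^6(C\times X)$.
\end{theorem}

\begin{proof}
Let $V=\{q=h=0\}\subset\PP^5$ be a very general intersection of a quadric and
a cubic. The cubic fivefold $x_0q+h=0$ has a single node. Its blow-up $Y$ at
the node is also the blow-up of $\PP^5$ along $V$. Hence there is an
isomorphism of Hodge structures $H_5(Y)\to H_3(V)$ induced by a
correspondence. So $Y$ has level one and is an admissible resolution, and (L)
for $Y$ would imply (L) for $V$. By Theorem \ref{T:thirteen} the threefold $V$
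fails (L). Thus $Y$ fails (L), and so does $X$ by Theorem \ref{T:special}. As
$H_5(X)$ is torsion free, the assertions follow from Lemmas \ref{L:RL} and
\ref{L:hodge}(i).
\end{proof}

\end{document}
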